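\documentclass[aip]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\RE}{{\rm Re}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Edge and Cusp Universality for Products of Complex and Hermitian Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenvalues of the product $gxg^*$ of a complex rectangular matrix $g$ and a Hermitian matrix $x$ are determinantal when $g$ is drawn from a P\'olya ensemble. We study this product without such a structure. The matrix $g$ is unitarily invariant with arbitrary prescribed singular values, and $x$ is fixed and may be indefinite. We prove that the local statistics are given by the Airy kernel and the Tracy--Widom law at the soft edges, inner ones included, and by the Pearcey kernel at the cusps. The same holds for the sum of two randomly rotated Hermitian matrices. The limiting spectra of the two matrices need not have densities. The proof brings all these models into one normal form, shows that the correlation functions are asymptotically polynomial in the spectral moments beyond the fourth, and identifies this polynomial by interpolation from determinantal ensembles.
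\ \\
{\bf Keywords:} products of random matrices; free convolution; universality; Tracy--Widom law; Pearcey kernel.\\
{\bf MSC:} 60B20, 15B52, 46L54
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Products of random matrices are understood in two very different degrees of generality. Free probability gives the limiting level density whenever the factors are independent and unitarily invariant. The statistics of individual eigenvalues have mostly been obtained from determinantal formulas, which are available only for special factors. For the product $gxg^*$ with an indefinite Hermitian matrix $x$, Forrester, Ipsen and Liu~\cite{FIL} found such formulas when $g$ is Gaussian. Kieburg~\cite{Kieburg} constructed the spherical transform for this product and extended the formulas to all P\'olya ensembles, as a basis for the analysis of large dimensions. Behind such an analysis stands the question of universality. Do the limits of the solvable ensembles persist when the singular values of $g$ are arbitrary?

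For two matrices with arbitrary spectra, most of what is known concerns the sum $A+UBU^*$ with a Haar distributed $U$. Che and Landon~\cite{CL} proved bulk universality. Ji and Park~\cite{JP} proved the Tracy--Widom law for the largest eigenvalue when the two limiting spectra have densities with power law edges; see also~\cite{BES,Ahn}. Ding and Ji~\cite{DJ} proved local laws for the product of two positive matrices. For polynomials in Wigner matrices, bulk universality is due to Guionnet, Huang and Wang~\cite{GHW}, who use the characterisation~\cite{BH} and leave the edges open.

The third generic type of local statistics, after the bulk and the edge, appears at a cusp, where two bands of the spectrum merge. Its kernel is the Pearcey kernel~\cite{BrH,TW}. It has been derived for deformed Gaussian and Wishart matrices~\cite{CP,HHN}, and its universality has been proven for Wigner-type and correlated matrices~\cite{EKS,EHR}. Free convolutions have cusps as well~\cite{Moreillon}. To our knowledge their local statistics have remained open for two arbitrary spectra, for the sum as well as for the product.

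We prove edge and cusp universality for both models. The main result is Theorem~\ref{thm:main}. It allows rectangular $g$, indefinite $x$, any ranks, several bands and purely atomic spectra. At an edge it needs no rate of convergence of the two spectra.

The proof has three parts. First, a M\"obius transformation turns the eigenvalue equation into $\det(1-aUbU^*)=0$ with traceless $a$ and $b$. This centring goes back to Haagerup~\cite{Haagerup}. Second, we express the correlation functions by partial diagonalisation and a duality for characteristic polynomials, a combination that Maltsev and Osman~\cite{MO} used for non-Hermitian matrices. At an edge or a cusp the resulting integral has a degenerate saddle, and we do not evaluate it. We only show that, once four moments of $b$ are fixed, it is close to a polynomial of bounded degree in finitely many further moments. Third, such a polynomial is determined by its values on an arbitrarily small open set. We choose a set where $b$ has a Gaussian component, so that determinantal formulas apply. The comparison with Gaussian divisible matrices follows the spirit of~\cite{Johansson,TV}, but the moments here are those of a spectrum and not of independent entries.

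Section~\ref{sec:pre} contains the notation and two quoted results. In Section~\ref{sec:frames} we describe the edges and cusps. Universality is proven in Subsection~\ref{sec:normal} for the normal form and in Subsection~\ref{sec:prod} for products and sums. Section~\ref{sec:concl} lists open problems. The longer proofs are deferred to the Appendices.

\section{Preliminaries}\label{sec:pre}

Let $g$ be a complex $l\times N$ random matrix with prescribed singular values, whose law is invariant under right multiplication by unitary matrices. Let $x$ be Hermitian. The non-zero eigenvalues of $gxg^*$ are distributed like those of the first of the two matrices
\begin{equation}\label{models}
X=A^{1/2}UBU^*A^{1/2}\quad\text{(product)},\qquad X=A+UBU^*\quad\text{(sum)}.
\end{equation}
Here $U$ is Haar distributed on ${\rm U}(N)$, $B=x$, and $A\geq0$ has the eigenvalues of $g^*g$. In the sum, $A$ and $B$ are any fixed Hermitian matrices. We use the following conventions.
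\begin{enumerate}
\item We put $\iota_z(t)=z/t$ for the product and $\iota_z(t)=z-t$ for the sum. For the product we always assume $z\neq0$.
\item The bracket $\av{h}$ is the normalised trace, or the mean of a random variable. For matrices whose size does not depend on $N$, $\tr$ is the trace and $|\cdot|$ the Hilbert--Schmidt norm. The operator norm is $\|\cdot\|$.
\item The matrix $\Gamma$ is a GUE matrix with $\E\av{\Gamma^2}=1$, independent of $U$.
\item An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. Positive constants $c,C$ do not depend on $N$.
\end{enumerate}

The Airy and Pearcey kernels are
\begin{equation}\label{kernels}
\begin{split}
K_{\rm Ai}(\xi,\xi')&=\iint\frac{du\,dv}{(2\pi i)^2}\,\frac{e^{u^3/3-\xi u-v^3/3+\xi'v}}{v-u},\\
K_\tau(\xi,\xi')&=\iint\frac{du\,dv}{(2\pi i)^2}\,\frac{e^{u^4/4-\tau u^2/2+\xi u-v^4/4+\tau v^2/2-\xi'v}}{v-u}.
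\end{split}
\end{equation}
All contours consist of rays through the origin. For $K_{\rm Ai}$, $u$ runs from $\infty e^{i\pi/3}$ to $\infty e^{-i\pi/3}$ and $v$ from $\infty e^{-2i\pi/3}$ to $\infty e^{2i\pi/3}$. For $K_\tau$, $u$ runs from $\pm\infty e^{i\pi/4}$ to $\pm\infty e^{-i\pi/4}$ and $v$ runs up the imaginary axis. We say that random points $\xi_j$ \emph{converge to} a kernel $K$ if
\begin{equation}\label{conv}
\lim_{N\to\infty}\E\sum_{j_1,\ldots,j_k\ {\rm distinct}}F(\xi_{j_1},\ldots,\xi_{j_k})=\int_{\mathbb R^k}d\xi\,F(\xi)\det[K(\xi_i,\xi_j)]_{i,j=1}^k
\end{equation}
for all $k$ and all continuous, compactly supported $F$. We abbreviate the sum by $\sum F$. This implies convergence in law of the point process. It also bounds all moments of the local counts, so it is unaffected if w.o.p.\ the points in each compact set are moved by $o(1)$.

The \emph{free model} of a polynomial in $U$, $U^*$ and fixed matrices arises by replacing $U$ with a Haar unitary that is free from $\mathbb C^{N\times N}$. We need the following weak form of a theorem of Parraud.

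\begin{theorem}[Comparison with the Free Model, see~{\cite[Theorem~1.1]{Parraud}}]\label{thm:free}\

Let $P$ be a fixed self-adjoint polynomial, with coefficients in $\mathbb C^{2\times2}$, in $U$, $U^*$ and deterministic matrices of norm at most $R$. Let $f$ be smooth and compactly supported. Then $\E\av{f(P)}$ differs from its value in the free model by $O(N^{-3/2})$, uniformly in the deterministic matrices.
\end{theorem}

A function of $U$ that is $L$-Lipschitz in the Hilbert--Schmidt norm deviates from its mean by more than $t$ with probability at most $2e^{-cNt^2/L^2}$, see~\cite{Meckes}. Hence, for fixed $\Lambda$ and $\epsilon>0$,
\begin{equation}\label{transfer}
P\leq\Lambda\ \text{ in the free model}\quad\Longrightarrow\quad P\leq\Lambda+\epsilon\ \text{ w.o.p.}
\end{equation}
Indeed, the mean number of eigenvalues above $\Lambda+\epsilon/2$ is $O(N^{-1/2})$, and the largest eigenvalue is Lipschitz.

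The second tool is Zirnbauer's fermionic colour--flavour transformation, written for determinants.

\begin{theorem}[Colour--Flavour Transformation, see~\cite{Zirnbauer}]\label{thm:cft}\

Let $U'$ be Haar distributed on ${\rm U}(n)$, and let $\sigma$ be the probability measure on $\mathbb C^{m\times m}$ with density proportional to $\det(1+QQ^*)^{-2m}$. For all matrices $\mathcal N,\mathcal L_i,\mathcal R_i$ of matching sizes,
\begin{equation}
\begin{split}
&\E\det[\mathcal N+\mathcal L_1(1_m\otimes U')\mathcal R_1+\mathcal L_2(1_m\otimes U'^*)\mathcal R_2]\\
&\qquad=d_{n,m}\int\frac{d\sigma(Q)}{\det(1+QQ^*)^n}\det[\mathcal N+\mathcal L_1(Q\otimes1_n)\mathcal R_2-\mathcal L_2(Q^*\otimes1_n)\mathcal R_1].
\end{split}
\end{equation}
The normalising constant $d_{n,m}$ is $O(n^{m^2})$ for fixed $m$.
\end{theorem}

\section{Frames, Edges and Cusps}\label{sec:frames}

Let $A$ and $B$ be matrices or random variables with compactly supported spectral measures $\mu$ and $\nu$, where $A\geq0$ for the product. We assume throughout that
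\begin{equation}\label{three}
\text{neither measure is a point mass, and one of them has at least three points in its support.}
\end{equation}
Two matrices with two eigenvalues each lead to the classical Jacobi ensemble. By the \emph{free convolution} we mean $\mu\boxtimes\nu$ for the product and $\mu\boxplus\nu$ for the sum.

\begin{definition}[Frames, Edges and Cusps]\label{def:frame}\

A \emph{frame} at $E\in\mathbb R$ is a real M\"obius map $\phi$ with two properties. First, $\phi$ has no pole on ${\rm supp}\,\mu$, and $\tilde\phi=1/(\phi\circ\iota_E)$ has no pole on ${\rm supp}\,\nu$. Second, with
\begin{equation}\label{ab}
a(\zeta)=\phi\circ\iota_E\circ\iota_{E+\zeta}(A),\quad a=a(0),\quad b=\tilde\phi(B),\quad\alpha_j=\av{a^j},\quad\beta_j=\av{b^j},
\end{equation}
we have $\alpha_1=\beta_1=0$ and $\beta_2=1$. The parameters of the frame are
\begin{equation}\label{param}
\lambda=\alpha_2,\qquad\gamma=\alpha_3+\beta_3,\qquad\kappa=\alpha_4+\beta_4+2\alpha_3\beta_3-2,\qquad\theta=\av{a'(0)}.
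\end{equation}
The point $E$ is an \emph{edge} if it has a frame with $\lambda=1$ and $\gamma\neq0$. It is a \emph{cusp} if it has a frame with $\lambda=1$ and $\gamma=0$.
\end{definition}

We have $\theta=-\av{A\phi'(A)}/E$ for the product and $\theta=-\av{\phi'(A)}$ for the sum. Since $\phi'$ has a constant sign, $\theta\neq0$. If $\lambda=1$, then
\begin{equation}\label{kappa}
\kappa-\gamma^2=\av{(a^2-\alpha_3a-1)^2}+\av{(b^2-\beta_3b-1)^2}>0
\end{equation}
by~\eqref{three}.

Frames simplify the eigenvalue equation. Multiply $1-\phi(\iota_E\iota_zs)\tilde\phi(t)$ by its two denominators. The result is affine in $s$ and in $t$ and vanishes at $t=\iota_zs$, so it is a non-zero multiple of $st-z$ or of $s+t-z$, respectively. This identity remains true for matrices if all functions of $s$ stand on the left. Thus, for small real $\zeta$,
\begin{equation}\label{reduce}
\dim\ker(X-E-\zeta)=\dim\ker(1-a(\zeta)Y),\qquad Y=UbU^*.
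\end{equation}

Neighbouring frames correspond to fixed points of the map
\begin{equation}
f_\zeta=\mathcal B_{a(\zeta)}\circ\mathcal B_b,\qquad\mathcal B_h(u)=\frac{\av{h(1-uh)^{-1}}}{\av{(1-uh)^{-1}}}.
\end{equation}
Indeed, let $f_\zeta(u)=u$ with $\zeta,u$ small, and put $u'=\mathcal B_b(u)$. Then
\begin{equation}\label{reframe}
a_*=\frac{a(\zeta)-u}{1-u'a(\zeta)},\qquad b_*=\frac{b-u'}{1-ub}
\end{equation}
are centred, and differentiation gives $\av{a_*^2}\av{b_*^2}=f_\zeta'(u)$. Moreover,
\[
(1-u'a(\zeta))(1-a_*Ub_*U^*)(1-uY)=(1-uu')(1-a(\zeta)Y),
\]
and this identity persists when $\zeta$ varies at fixed $u,u'$. After rescaling we obtain a frame at $E+\zeta$ with $\lambda=f_\zeta'(u)$. For $\lambda=1$ the Taylor expansion reads
\begin{equation}\label{Taylor}
f_\zeta(u)-u=\theta\zeta+\gamma u^2+\kappa u^3+O(|\zeta u|+|\zeta|^2+|u|^4).
\end{equation}
The fixed point equation is the subordination equation of free probability~\cite{BB,AHK} in a M\"obius coordinate, and the poles of $\phi$ and $\tilde\phi$ are the values of the subordination functions. So Eq.~\eqref{Taylor} is the familiar square root at an edge and the cubic root at a cusp.

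The next proposition shows that under mild conditions our definition captures all endpoints of the spectrum. It is proven in Appendix~\ref{app:class}.

\begin{proposition}[Classification]\label{prop:class}\

Assume that $\int(t-\omega)^{-2}d\mu(t)=\infty$ for all $\omega\in{\rm supp}\,\mu$, and likewise for $\nu$. Let $E$ satisfy $\mu(\{s\})+\nu(\{\iota_Es\})<1$ for all $s$. Then one of the following holds.
\begin{enumerate}
\item The subordination equation at $E$ has a non-real solution, and $E$ is an interior point of the support of the free convolution.
\item There is a frame at $E$ with $\lambda<1$, and $E$ lies outside the support.
\item The point $E$ is an edge or a cusp.
\end{enumerate}
If $E$ is a boundary point of the support, then it is an edge.
\end{proposition}

The integral condition holds for finitely many atoms. It also holds for densities on finitely many intervals that are continuous and positive inside and vanish at most linearly at the endpoints.

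\begin{proposition}[Frames at Finite $N$]\label{prop:finite}\

Let $A=A_N$ and $B=B_N$ be uniformly bounded, with spectral measures $\mu_N\to\mu$ and $\nu_N\to\nu$. Let $\phi$ be the frame of an edge or a cusp $E$ of $(\mu,\nu)$, and assume that $\|\phi(A)\|$ and $\|\tilde\phi(B)\|$ stay bounded. Then $(\mu_N,\nu_N)$ has frames $\phi_N\to\phi$ at points $E_N\to E$, with $\lambda_N=1$ for an edge and $\gamma_N=0$ for a cusp. They are unique for large $N$, and
\begin{equation}\label{rate}
|E_N-E|+|\lambda_N-1|\leq C\,[W_1(\mu_N,\mu)+W_1(\nu_N,\nu)],
\end{equation}
where $W_1$ is the Wasserstein distance.
\end{proposition}

\begin{proof}
Form $f^{(N)}_\zeta$ from $A_N,B_N$ and the limiting map $\phi$. In a complex neighbourhood of $(\zeta,u)=(0,0)$, its distance to $f_\zeta$ is bounded by the right hand side of~\eqref{rate}. Since $\theta\neq0$, the fixed point equation can be solved for $\zeta$. By~\eqref{reframe} the nearby frames form a family with analytic parameters $\lambda_N(u)$ and $\gamma_N(u)$, which converge at the same rate. In the limit we have $\zeta=O(u^2)$, $a_*=a+u(a^2-1)+O(u^2)$ and $b_*=b+u(b^2-1)+O(u^2)$. This gives $\lambda(u)-1=2\gamma u+O(u^2)$ and, at a cusp, $\gamma(u)=3\kappa u+O(u^2)$. These simple zeros persist at finite $N$.
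\end{proof}

\begin{example}[A Cusp of an Indefinite Product]\

Let $\mu=(\delta_{1/3}+\delta_3)/2$ and $\nu=(6\delta_{-1}+\delta_{3/5}+\delta_{5/3})/8$. Then $\phi(s)=2(1-s)/(1+s)$ is a frame at $E=1$, in which $a$ takes the values $\pm1$ and $b$ the values $0,\pm2$. This is a cusp with $\kappa=3$ and $\theta=3/4$.
\end{example}

\section{Local Spectral Statistics}\label{sec:local}

\subsection{Universality for the Normal Form}\label{sec:normal}

We now forget how $a(\zeta)$ and $b$ were constructed.

\begin{definition}[Normal Form]\

A \emph{normal form} with constant $R$ consists of a Hermitian matrix $b$ and a holomorphic matrix function $a(\zeta)$ on $|\zeta|<1/R$ that is Hermitian for real $\zeta$. With the notation of~\eqref{ab} and~\eqref{param}, we require
\[
\|a(\zeta)\|,\|b\|\leq R,\qquad\alpha_1=\beta_1=0,\qquad\beta_2=1,\qquad|\theta|\geq1/R,\qquad\kappa-\gamma^2\geq1/R.
\]
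Its \emph{roots} $\zeta_j$ are the real points where $1-a(\zeta)Y$ is singular, counted with the dimension of the kernel.
\end{definition}

\begin{theorem}[Universality for the Normal Form]\label{thm:normal}\

Consider a sequence of normal forms with a common constant $R$.
\begin{enumerate}
\item If $\lambda=1$ and $|\gamma|\geq1/R$, then $\xi_j=-\theta\gamma^{-1/3}N^{2/3}\zeta_j$ converge to $K_{\rm Ai}$, where the cube root is real. Moreover, for every small fixed $\epsilon>0$, $\max\{\xi_j:|\zeta_j|\leq\epsilon\}$ converges to the GUE Tracy--Widom law.
\item If $\gamma=o(N^{-1/4})$ and $\sqrt{N/\kappa}\,(1-\lambda)\to\tau\in\mathbb R$, then $\xi_j=\theta\kappa^{-1/4}N^{3/4}\zeta_j$ converge to $K_\tau$.
\end{enumerate}
\end{theorem}

The proof rests on three propositions, which are proven in Appendix~\ref{app:local}. The first concerns the Hermitian matrix
\begin{equation}
M=\begin{pmatrix}a&-1\\-1&Y\end{pmatrix},
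\end{equation}
whose kernel has the same dimension as that of $1-aY$.

\begin{proposition}[Almost Null Vectors]\label{prop:null}\

Let $a,b,T$ be Hermitian of norm at most $R$, with $\alpha_1=\beta_1=0$.
\begin{enumerate}
\item If $\alpha_2\beta_2\leq1-1/R$, then $\|M^{-1}\|\leq C$, both in the free model and w.o.p.
\item Let $\kappa-\gamma^2\geq1/R$. For each $\delta>0$ there is an $\epsilon>0$ such that, if $|\alpha_2-1|,|\beta_2-1|\leq\epsilon$, then w.o.p.\ every unit vector $\psi=(v,w)$ with $\|M\psi\|\leq\epsilon$ satisfies
\begin{equation}
\bigl|\|v\|^2-\tfrac12\bigr|+|v^*w|+\bigl|v^*Tv-\tfrac12\av T\bigr|\leq\delta.
\end{equation}
\end{enumerate}
\end{proposition}

This will allow us to pass to the eigenvalues $q_j$ of the \emph{reduced model}
\begin{equation}
H=a^{-1}-UbU^*.
\end{equation}
Here we assume that $\|a\|,\|b\|\leq R$, $\alpha_1=\beta_1=0$, $\beta_2=1$ and $\beta_4-\beta_3^2-1\geq1/R$, and that the eigenvalues of $a$ are non-zero and at least $N^{-4}$ apart. We study a window $[-\eta,\eta]$ in three regimes:
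\begin{enumerate}
\item[(E)] $\lambda=1$, $|\gamma|\geq1/R$ and $\eta=RN^{-1/2}$;
\item[(C)] $|\lambda-1|\leq RN^{-1/2}$ and $\eta=RN^{-3/4}$;
\item[(G)] $N^{-1/4}/R\leq1-\lambda\leq\epsilon_0$ and $\eta=1/N$, where $\epsilon_0=\epsilon_0(R)$ is small.
\end{enumerate}
The next proposition is the central step.

\begin{proposition}[Polynomial Dependence beyond Four Moments]\label{prop:four}\

For each $k$ there is an integer $J$, independent of $R$, with the following property. In the regimes (E) and (C), let $F$ be continuous and supported in $[-\eta,\eta]^k$, with $|F|\leq1$. Then
\begin{equation}
\E\sum F(q_{j_1},\ldots,q_{j_k})=\mathsf P(\beta_5,\ldots,\beta_J)+O(1/N)
\end{equation}
uniformly in $a,b,F$. The polynomial $\mathsf P$ has degree at most $J$ and depends only on $N,R,F,a,\beta_3,\beta_4$. In the regime (G), w.o.p.\ there is no eigenvalue in $[-\eta/2,\eta/2]$.
\end{proposition}

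We have no useful direct bound on the coefficients of $\mathsf P$. It is controlled through its values at the following ensembles.

\begin{proposition}[A Gaussian Component]\label{prop:gauss}\

Let $a$ and $\beta_3,\beta_4$ belong to reduced models that satisfy one of the two hypotheses of Theorem~\ref{thm:normal}. Fix $t\in(0,1)$. Let $b^\circ$ be bounded and centred, with second, third and fourth free cumulants $1-t$, $\beta_3$ and $\beta_4-2$ up to $O(1/N)$. Scale the eigenvalues $q_j$ of
\[
a^{-1}-Ub^\circ U^*-\sqrt t\,\Gamma
\]
to points $\xi_j$ as in Theorem~\ref{thm:normal} with $\theta=1$. Then the $\xi_j$ converge to the kernel stated there. In the first case we also have, for $L>0$ and fixed $R'$,
\begin{equation}\label{tail}
\limsup_{N\to\infty}\E\,\#\{j:\ \xi_j\geq L,\ |q_j|\leq R'N^{-1/2}\}\leq Ce^{-cL}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
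\emph{Passage to the reduced model.} Let $\vartheta_j$ be the ordered eigenvalues of $M$. We deform $M$ in three ways: $a\to a(\zeta)$, $Y\to Y+q$, or $a\to a+q$. An ordered eigenvalue is Lipschitz in the parameter, and almost everywhere its derivative is $\psi^*\dot M\psi$ for a unit eigenvector $\psi$. We apply Proposition~\ref{prop:null} with $T=a'(0)$. As long as the eigenvalue and the parameter are small, the derivative is $\theta/2+O(\delta)$ for the first deformation and $1/2+O(\delta)$ for the other two. So each small $\vartheta_j$ crosses zero exactly once near the origin, namely where $\theta\zeta$, respectively $q$, equals $-2\vartheta_j(1+O(\delta))$.

By~\eqref{kappa}, one of $\beta_4-\beta_3^2-1$ and $\alpha_4-\alpha_3^2-1$ is bounded below. In the first case we use the second deformation, which is singular at the eigenvalues of $a^{-1}-Y$. In the second case we pass to $a(\zeta)/\sqrt\lambda$ and $\sqrt\lambda\,b$, use the third deformation, and exchange the names of $a$ and $b$. This changes $\gamma,\kappa,\theta$ by $O(\lambda-1)$. Finally, a perturbation of size $O(N^{-2})$ that preserves $\alpha_1,\alpha_2$ makes the eigenvalues of $a$ non-zero and separated. Thus, for every $\delta>0$, w.o.p.\ the roots in a fixed neighbourhood of the origin are matched with the eigenvalues of a reduced model by
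\begin{equation}\label{match}
\theta\zeta_j=q_j(1+O(\delta))+O(N^{-2}).
\end{equation}
It therefore suffices to prove convergence of the $q_j$.

\emph{Interpolation.} Fix $k$ and a test function of the scaled variables, and take $J$ even. We may assume that $\beta_3$ and $\beta_4$ converge. A vector $(m_1,\ldots,m_J)$ with a positive definite Hankel matrix is the moment vector of a finitely supported measure that depends continuously on it, by Gauss quadrature. Free convolution with the semicircle law of variance $t$ acts on moment vectors as a triangular polynomial bijection. It maps the positive definite vectors onto an open set $\mathcal O_t$. The Hankel matrix of $(0,1,\beta_3,\beta_4)$ is uniformly positive definite, and every positive definite vector can be extended to one of length $J$. So for a small fixed $t$ there is a fixed cube in $\mathbb R^{J-4}$ such that $(0,1,\beta_3,\beta_4,m)$ stays in a compact subset of $\mathcal O_t$ for all $m$ in the cube and all large $N$. In the cube we fix a product grid with $J+1$ points in each direction.

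Let $m$ be a grid point. Rounding the quadrature weights to multiples of $1/N$ and centring gives a matrix $b^\circ$ as in Proposition~\ref{prop:gauss}. By the genus expansion and Gaussian concentration, w.o.p.\ $h=b^\circ+\sqrt t\,\Gamma$ is bounded and its first $J$ moments equal $(0,1,\beta_3,\beta_4,m)+O(N^{-9/10})$. We correct it to
\[
\tilde b=h+\sum_{j=0}^{J-1}c_jh^j.
\]
The Jacobian matrix of the first $J$ moments of $\tilde b$ at $c=0$ is $[i\av{h^{i+j-1}}]$. Its inverse is bounded w.o.p., because a free convolution with a semicircle law has a bounded density~\cite{Biane}. By the inverse function theorem there are $c_j=O(N^{-9/10})$ for which the moments are exactly $(0,1,\beta_3,\beta_4,m)$.

We enlarge $R$ so that it bounds all the matrices $\tilde b$; this does not change $J$. Then we apply Proposition~\ref{prop:four} to $\tilde b$, conditionally on $\Gamma$. The eigenvalues of $a^{-1}-U\tilde bU^*$ and $a^{-1}-UhU^*$ differ by $O(N^{-9/10})$, and $U\Gamma U^*$ is a GUE matrix independent of $U$. Hence Proposition~\ref{prop:gauss} shows that $\mathsf P(m)$ tends to the right hand side of~\eqref{conv}. This limit is the same for all grid points. For the original matrix $b$, Lagrange interpolation gives
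\begin{equation}
\mathsf P(\beta_5,\ldots,\beta_J)=\sum_m l_m\,\mathsf P(m),\qquad\sum_ml_m=1,\qquad|l_m|\leq C.
\end{equation}
This proves convergence to the two kernels. The same argument, with $k=1$ and a continuous majorant of the indicator function, transfers the bound~\eqref{tail} to $b$.

\emph{The Tracy--Widom law.} In view of~\eqref{tail} it remains to exclude roots with $\theta\zeta/\gamma<0$ and $N^{-1/2}\leq|\zeta|\leq\epsilon$. For such $\zeta$, Eq.~\eqref{Taylor} gives a real fixed point $u=O(|\zeta|^{1/2})$ for which $1-f_\zeta'(u)$ is positive and of order $|\zeta|^{1/2}$. By~\eqref{reframe} we obtain a normal form centred at $\zeta$ that has the same roots and lies in the regime (G). By~\eqref{match} and Proposition~\ref{prop:four}, w.o.p.\ there is no root within $c/N$ of $\zeta$. A union bound finishes the proof.
\end{proof}

\subsection{Products and Sums}\label{sec:prod}

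Proposition~\ref{prop:finite} provides a normal form at $E_N$, and by Eq.~\eqref{reduce} its roots are the eigenvalues of $X-E_N$. So Theorem~\ref{thm:normal} gives our main result.

\begin{theorem}[Edge and Cusp Universality]\label{thm:main}\

Let $z_j$ be the eigenvalues of the product or of the sum in~\eqref{models}. Let $A$ and $B$ be uniformly bounded, with spectral measures that converge to $\mu$ and $\nu$ satisfying~\eqref{three}. Let $E$ be an edge or a cusp with frame $\phi$ and parameters $\gamma,\kappa,\theta$. Assume that $\|\phi(A)\|$ and $\|\tilde\phi(B)\|$ stay bounded, and take $E_N$ and $\lambda_N$ from Proposition~\ref{prop:finite}.
\begin{enumerate}
\item At an edge, the points
\begin{equation}
\xi_j=-\theta\gamma^{-1/3}N^{2/3}(z_j-E_N)
\end{equation}
converge to the Airy kernel. For every small fixed $\epsilon>0$, $\max\{\xi_j:|z_j-E_N|\leq\epsilon\}$ converges to the GUE Tracy--Widom law.
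\item At a cusp, if $\sqrt{N/\kappa}\,(1-\lambda_N)\to\tau\in\mathbb R$, the points
\begin{equation}
\xi_j=\theta\kappa^{-1/4}N^{3/4}(z_j-E_N)
\end{equation}
converge to the Pearcey kernel $K_\tau$.
\end{enumerate}
\end{theorem}

If the eigenvalues of $A$ and $B$ are the quantiles of $\mu$ and $\nu$, then Eq.~\eqref{rate} shows that $\tau=0$ and that $E_N$ can be replaced by $E$. Random spectra that are independent of $U$ are treated by conditioning.

\begin{corollary}[All Soft Endpoints]\label{cor:TW}\

Let the spectral measures of $A$ and $B$ converge to $\mu$ and $\nu$, and let all their eigenvalues lie within $o(1)$ of the respective supports. Then the first part of Theorem~\ref{thm:main} holds at every boundary point $E$ of the support of the free convolution to which Proposition~\ref{prop:class} applies. If $E$ is the right or the left end of the support, the largest or the smallest eigenvalue of $X$, respectively, has Tracy--Widom fluctuations.
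\end{corollary}

\begin{proof}
By Proposition~\ref{prop:class}, $E$ is an edge. The poles of its frame lie off the supports, so $\phi(A)$ and $\tilde\phi(B)$ stay bounded. By strong asymptotic freeness~\cite{CM}, all eigenvalues of $X$ lie within $o(1)$ of the limiting support.
\end{proof}

\begin{remark}[On the Assumptions]\

The bound on $\phi(A)$ and $\tilde\phi(B)$ forbids outliers only near the two poles. Some such condition is necessary, because outliers there cause the transition of~\cite{BBP}. Likewise, endpoints with non-universal statistics can occur when the integral condition of Proposition~\ref{prop:class} fails, as in~\cite{LS}.
\end{remark}

\begin{example}[Products with an External Source]\

Theorem~\ref{thm:normal} also applies to $X=x_0+gUxU^*g^*$, where the fixed matrices $x_0$ and $gg^*$ need not commute. For real $c_0,c_1,c_2$ put
\[
b=\frac{x-c_0}{c_1+c_2(x-c_0)},\qquad a(\zeta)=c_2+c_1\,g^*(E+\zeta-x_0-c_0gg^*)^{-1}g.
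\]
If the inverses exist and $c_1\neq0$, a Schur complement gives Eq.~\eqref{reduce}. So $X$ has Airy or Pearcey statistics at every $E$ for which this pair satisfies the hypotheses of Theorem~\ref{thm:normal}.
\end{example}

\section{Conclusions}\label{sec:concl}

The soft edges and the cusps of $gxg^*$ carry the Airy and the Pearcey statistics for arbitrary singular values of $g$ and eigenvalues of $x$. In a frame, the product and the sum become the same problem, and the two spectra enter the limit only through the location $E_N$ and the four numbers~\eqref{param}. The determinantal ensembles are still essential for the proof, because they supply the interpolation nodes.

Several cases are not covered. We have not treated critical outliers, nor gaps whose width tends to zero more slowly than $N^{-3/4}$. For real matrices the Jacobian of the partial diagonalisation is the modulus of a determinant, so Theorem~\ref{thm:cft} does not apply to it. For general polynomials in several rotated matrices the frames become matrix valued, and one would need a replacement for the Gaussian nodes.

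\appendix

\section{Proofs of Sec.~\ref{sec:frames}}

\subsection{Proof of Proposition~\ref{prop:class}}\label{app:class}

Put $G_\mu(\omega)=\av{(\omega-A)^{-1}}$ and $c_\mu(\omega)=\omega-1/G_\mu(\omega)$. A M\"obius map with pole $\omega$ has mean zero under $\mu$ exactly when its zero is $c_\mu(\omega)$. The function $c_\mu$ exchanges the two half-planes, and it is a M\"obius map only if $\mu$ has two support points. Hence
\[
\Phi_E=\iota_E\circ c_\mu\circ\iota_E\circ c_\nu
\]
maps the upper half-plane into itself and is not an automorphism. The subordination equation is $\Phi_E(\omega_2)=\omega_2$. We put $\omega_1=\iota_Ec_\nu(\omega_2)$. If $\omega_1$ and $\omega_2$ lie off the supports, the map $\phi$ with pole $\omega_1$ and zero $c_\mu(\omega_1)$ makes $a$ and $b$ centred. In the coordinate $u=1/\tilde\phi(\omega)$, the map $\Phi_{E+\zeta}$ becomes $f_\zeta$. We realise $A$ and $B$ as free operators. By the identity behind~\eqref{reduce}, $E$ lies in the support exactly when $1-ab$ is not invertible.

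Suppose first that $\Phi_E$ has a non-real fixed point. Then the values of $a$ and $1/b$ lie on a circle $|w|^2=\RE(pw)+r$. Taking means gives $\av{a^*a}=r$ and $\av{b^*b}=1/r$. By freeness the elements $(ab)^n$ are orthonormal in $L^2$. So $1-ab$ maps $\sum_{n<L}(ab)^n$, which has norm $\sqrt L$, to an element of norm $\sqrt2$, and it is not invertible. By the Schwarz lemma the fixed point is attracting, so it persists near $E$. This is the first case.

Otherwise the Denjoy--Wolff theorem~\cite{Shapiro} gives a fixed point $\omega_2\in\mathbb R\cup\{\infty\}$ with angular derivative at most one. By the Julia--Carath\'eodory theorem, $c_\nu$ and $c_\mu$ have finite angular derivatives at $\omega_2$ and $\omega_1$. Suppose that $\omega_1\in{\rm supp}\,\mu$. The integral condition says that $G_\mu$ has no finite angular derivative there. As $G_\mu=1/(\omega-c_\mu)$, this forces $c_\mu(\omega_1)=\omega_1$, and then $|c_\mu'(\omega_1)|=1/\mu(\{\omega_1\})-1$. It follows that $\omega_2=\iota_E\omega_1$ and $c_\nu(\omega_2)=\omega_2$. The angular derivative of $\Phi_E$ is therefore
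\[
\left(\frac1{\mu(\{\omega_1\})}-1\right)\left(\frac1{\nu(\{\omega_2\})}-1\right)>1,
\]
a contradiction. The same argument excludes $\omega_2\in{\rm supp}\,\nu$. So there is a frame with $\lambda\leq1$. If $\lambda<1$, then $1-ab$ is invertible by the argument in Appendix~\ref{app:null}, which applies to any free centred pair. If $\lambda=1$, then $E$ is an edge or a cusp.

At a cusp, Eq.~\eqref{Taylor} and Rouch\'e's theorem give non-real fixed points for all small real $\zeta\neq0$. So a cusp is an interior point of the support, which proves the last claim.

\section{Proofs of Sec.~\ref{sec:local}}\label{app:local}

\subsection{Proof of Proposition~\ref{prop:null}}\label{app:null}

We first work in the free model, on the free product Hilbert space. The first algebra contains $a$ and $T$. The second contains $Y$, which we write as $b$ here. Let $P_i$ project onto the words whose first letter comes from the $i$th algebra, and put $\bar P_i=1-P_i$. Then $P_1\leq\bar P_2$, $P_2\leq\bar P_1$, and
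\begin{equation}\label{compress}
\bar P_ih\bar P_i=\av h\bar P_i\qquad\text{for $h$ in the $i$th algebra.}
\end{equation}
Let $\psi=(v,w)$ be a unit vector with $\|M\psi\|\leq\epsilon$. Put
\[
p=\bar P_1w,\qquad r=\bar P_1v,\qquad p'=\bar P_2v,\qquad r'=\bar P_2w.
\]
From $\|av-w\|\leq\epsilon$, $\|bw-v\|\leq\epsilon$ and~\eqref{compress} we get
\begin{equation}\label{chain}
\begin{split}
\|p\|-\epsilon&\leq\|\bar P_1aP_1v\|\leq\sqrt{\alpha_2}\,\|P_1v\|\leq\sqrt{\alpha_2}\,\|p'\|,\\
\|p'\|-\epsilon&\leq\|\bar P_2bP_2w\|\leq\sqrt{\beta_2}\,\|P_2w\|\leq\sqrt{\beta_2}\,\|p\|.
\end{split}
\end{equation}
If $\alpha_2\beta_2\leq1-1/R$, then $p$ and $p'$, and hence $P_1v$ and $P_2w$, are $O(\epsilon)$. It follows that $\|w\|\leq\sqrt{\alpha_2}\|v\|+O(\epsilon)$ and $\|v\|\leq\sqrt{\beta_2}\|w\|+O(\epsilon)$. This is impossible for small $\epsilon$. So $M^2\geq c$, and Eq.~\eqref{transfer} completes the first part.

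For the second part we may take $\alpha_2=\beta_2=1$, since rescaling changes $M$ by $O(\epsilon)$. Write $\approx$ for equality up to $O(\sqrt\epsilon)$. All inequalities in~\eqref{chain} are now equalities up to $O(\epsilon)$, and $a\bar P_1$ and $b\bar P_2$ are partial isometries. Therefore
\[
p'\approx P_1v\approx ap,\qquad p\approx P_2w\approx bp',\qquad v\approx r+ap,\qquad w\approx r'+bp'.
\]
Put $s=\|p\|^2\approx\|p'\|^2$, $d=\RE r^*p$, $d'=\RE r'^*p'$ and $y=\RE v^*w$. We compute with~\eqref{compress}. First,
\[
d=\RE v^*p\approx\RE(bw)^*(bp')\approx d'+\beta_3s.
\]
By symmetry $d'\approx d+\alpha_3s$, so $\gamma s\approx0$. Next, $w\approx av$ gives $y\approx2d+\alpha_3s$ and
\[
\|w\|^2-\|v\|^2\approx\alpha_3y+(\alpha_4-\alpha_3^2-1)s.
\]
Adding the symmetric relation yields $\gamma y+(\kappa-\gamma^2)s\approx0$. We multiply by $s$ and find $s^2\approx0$. So $\|P_1v\|$, $y$ and $\|w\|^2-\|v\|^2$ are $O(\epsilon^{1/8})$. By~\eqref{compress}, so is $v^*(T-\av T)v$.

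Let $\mathcal T$ be one of the Hermitian matrices that represent the three quadratic forms just estimated. We have shown that for each $\delta>0$ there is a $C_\delta$ with $\pm\mathcal T-C_\delta M^2\leq\delta$ in the free model. By~\eqref{transfer} the same holds w.o.p.\ with $2\delta$. Since ${\rm Im}\,v^*w=O(\epsilon)$, the claim follows.

\subsection{Proof of Proposition~\ref{prop:four}}\label{app:four}

In this proof the exponent in a factor $N^C$ depends only on $k$, while other constants may depend on $R$. The number $\delta>0$ is small and fixed in Step~4, and $D$ is large. We write $\Gr(V,V')$ for the $2k\times2k$ Gram matrix of the columns of two $N\times k$ matrices.

\paragraph*{Step 1: a counting formula.}
Let $Z=\diag(q_1,\ldots,q_k)$. For an $N\times k$ isometry $w$ put $V=a^{-1}w$, $y=w^*V$ and $s=V^*V-y^2$. We define
\begin{equation}
G=\Gr(V,aV)=\begin{pmatrix}y^2+s&y\\y&1\end{pmatrix},\qquad G'=\begin{pmatrix}(y-Z)^2+s&y-Z\\y-Z&1\end{pmatrix}.
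\end{equation}
Both have determinant $\det s$. The equation $Hw=wZ$ says that $W=U^*w$ satisfies
\begin{equation}\label{constraint}
U(bW,W)=(V-aVZ,aV).
\end{equation}
This forces $\Gr(bW,W)=G'$. It also gives $\|M(Ve,we)\|\leq\eta$ for all unit vectors $e\in\mathbb C^k$ when $\|Z\|\leq\eta$. By Proposition~\ref{prop:null}, w.o.p.\ all $k$-tuples of eigenvectors in the window have $\|G-1\|\leq\delta/2$. At the cost of $O(N^{-D})$ we may thus insert a continuous cutoff $\chi(G)\in[0,1]$ that equals one there and vanishes for $\|G-1\|\geq\delta$.

With respect to the normalised Haar measure for $w$, the partial diagonalisation $H=wZw^*+w_\perp H'w_\perp^*$ has the Jacobian
\[
\Delta_k(Z)^2\prod_{j=1}^k\frac{\pi^{N-j}}{(N-j)!}\det(H'-q_j)^2,
\]
where $\Delta_k$ is the Vandermonde determinant. So we have to integrate, over $Z$ and $w$, the density of $Hw$ at $wZ$ times the conditional expectation of this Jacobian. The law of $H$ is singular, but one may add $\epsilon\Gamma$ and let $\epsilon\to0$ at fixed $N$. This is legitimate because, by Eq.~\eqref{Fourier} below, the density of $Hw$ weighted with any polynomial in $H'$ is continuous where $s>0$.

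The matrix $Yw$ consists of $w^*Yw=W^*bW$ and a part orthogonal to $w$. The latter has the Gram matrix $W^*b^2W-(W^*bW)^2$ and a uniform angular part that is independent of $W$. Polar coordinates for it contribute the factor
\[
\pi^{k(k-1)/2-(N-k)k}\,(\det s)^{2k-N}\prod_{j=1}^k(N-k-j)!.
\]
Put $d^\circ W=(N/\pi e)^{Nk}dW$. By Stirling's formula, $\delta(W^*W-1)d^\circ W$ is the Haar measure times a constant of order $N^{k^2/2}$. We use this for $W$ and for $w$, and substitute $w=aV$, which produces $(\det a)^{2k}$. The result is
\begin{equation}\label{count}
\begin{split}
\E\sum F={}&c_N\int dZ\,F(Z)\Delta_k(Z)^2\int dy\,ds\,\frac{\chi(G)}{(\det s)^{N-2k}}\\
&\times\int d^\circ V\,d^\circ W\,\delta(\Gr(V,aV)-G)\,\delta(\Gr(bW,W)-G')\,\Psi+O(N^{-D}).
\end{split}
\end{equation}
Here $c_N\leq N^C$ depends only on $N$ and $k$, and each Dirac delta function fixes three Hermitian blocks. Moreover,
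\begin{equation}
\Psi=\E\prod_{j=1}^k\det(1-aUb_jU^*)^2,\qquad b_j=b+q_j-W(1+q_j-Z)W^*,
\end{equation}
where $U$ is uniform subject to~\eqref{constraint}. We have used $\det(H'-q_j)=\det(H-q_j+w(1+q_j-Z)w^*)$.

\paragraph*{Step 2: the determinants.}
Let $\Pi_1$ and $\Pi_2$ project onto the column spaces of $(V,aV)$ and $(bW,W)$. Then $U$ is the sum of $U_0=(V-aVZ,aV)G'^{-1}(bW,W)^*$ and a Haar unitary of size $n=N-2k$ between the complements. We write
\[
\det(1-aUb_jU^*)=\det\begin{pmatrix}U&a\\b_j&U^*\end{pmatrix}
\]
and apply Theorem~\ref{thm:cft} with $m=2k$. Let $\mathbf b$ be the direct sum of the $b_j$, each taken twice, and let $\hat Z=Z\oplus Z$. The transformation replaces $U$ by $U_0$, $a$ by $a+Q\otimes\Pi_1^\perp$, and $\mathbf b$ by $\mathbf b-Q^*\otimes\Pi_2^\perp$. We substitute $Q\to Q^{-1}$, which preserves $\sigma$, and put
\[
\mathsf c_1=(1+QQ^*)^{-1/2},\qquad\mathsf s_1=\mathsf c_1Q,\qquad\mathsf c_2=(1+Q^*Q)^{-1/2},\qquad\mathsf s_2=-\mathsf c_2Q^*.
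\]
Then $\mathsf c_i^2+\mathsf s_i\mathsf s_i^*=1$. The weight becomes $(\det\mathsf s_1\det\mathsf s_2)^n$, and we absorb it into the rows. This gives
\begin{equation}
\Psi=d_{n,2k}\int d\sigma(Q)\det\mathcal M,\qquad
\mathcal M=\begin{pmatrix}\Pi_1a+\Pi_1^\perp(\mathsf c_1+\mathsf s_1a)&U_0\\U_0^*&\Pi_2\mathbf b+\Pi_2^\perp(\mathsf c_2+\mathsf s_2\mathbf b)\end{pmatrix}.
\end{equation}
We compare $\mathcal M$ with
\[
\mathcal M_0=\diag(\mathsf c_1+\mathsf s_1\otimes a,\ \mathsf c_2+\mathsf s_2\hat Z+\mathsf s_2\otimes b).
\]
Their difference has bounded rank and bounded norm. More precisely,
\begin{equation}\label{lowrank}
\mathcal M-\mathcal M_0=\mathcal Y\mathcal K\mathcal Y^*,\qquad\mathcal Y=1_{2k}\otimes\diag\bigl((V,aV,a^2V),(W,bW,b^2W)\bigr),
\end{equation}
with a bounded matrix $\mathcal K$ that depends only on $G,Z,Q$. So $(\mathcal M_0\mathcal M_0^*+1/N)^{-1/2}\mathcal M$ is a contraction plus a matrix of bounded rank and of norm $O(\sqrt N)$. Hence
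\[
|\det\mathcal M|^2\leq N^C\det(\mathcal M_0\mathcal M_0^*+1/N).
\]

The matrix $\mathcal M_0\mathcal M_0^*$ splits into $2k\times2k$ blocks $P(t)$, one for each eigenvalue $t$ of $a$ or $b$. For bounded $P\geq0$ we have
\[
\log\det(P+1/N)\leq\tr(P-1)-c|P-1|^2+C/N.
\]
For the blocks of $a$, the mean of $\tr(P-1)$ is $(\lambda-1)|\mathsf s_1|^2$. For the blocks of $b$ put $T_1=\mathsf c_2\mathsf s_2^*+\mathsf s_2\mathsf c_2$, so that
\[
P(t)-1=tT_1+(t^2-1)\mathsf s_2\mathsf s_2^*+O(|Z|).
\]
Since $\beta_4-\beta_3^2-1\geq1/R$, the mean of $|P-1|^2$ is at least $c(|T_1|^2+|\mathsf s_2|^4)-C|Z|^2$. The mean of $\tr(P-1)$ is $\tr\hat Z(\mathsf s_2^*\mathsf c_2+\mathsf c_2\mathsf s_2)+O(|Z|^2)$. As $\mathsf c_2=1+O(|\mathsf s_2|^2)$, this is at most $C|Z|(|T_1|+|\mathsf s_2|^2+|Z|)$. In all three regimes $|Z|\leq CN^{-1/2}$ and $\lambda-1\leq CN^{-1/2}$. Therefore
\begin{equation}\label{fermion}
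|\det\mathcal M|+|\det\mathcal M_0|\leq CN^C\exp\bigl(-cN\min\{\|Q\|,1\}^4\bigr).
\end{equation}

\paragraph*{Step 3: the Gram matrices.}
Let $h$ be $a/\sqrt\lambda$ or $b$, with eigenvalues $t_i$ and moments $h_1=0$, $h_2=1$, $h_3$, $h_4$. In this step $G$ is any Hermitian matrix with Hermitian blocks and $\|G-1\|=O(\delta)$, and $y=G_{12}$. For $L(t)=L_0+L_1t+L_2t^2$ with $k\times k$ coefficients we define
\[
\Theta_h(G,L)=\tr(L_0G_{11}+L_1G_{12}+L_2G_{22})-k-\av{\log\det L(h)}.
\]
Let $L$ be Hermitian with $1/2\leq L(t_i)\leq2$. For a polynomial $\mathcal P$ in the entries of $V$ and $V^*$, Fourier inversion gives
\begin{equation}\label{Fourier}
\int d^\circ V\,\delta(\Gr(V,hV)-G)\,\mathcal P(V)=\Bigl(\frac N{2\pi}\Bigr)^{3k^2}\int d\Xi\;e^{N\Theta_h(G,L+i\Xi)}\,\E_{L+i\Xi}\mathcal P.
\end{equation}
Here $\Xi$ runs over the quadratic polynomials with Hermitian coefficients, and $\E_L$ is given by Wick's rule for independent rows of covariance $(NL(t_i))^{-1}$. We have
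\[
|\det(L+i\Xi)(t_i)|\geq\det L(t_i)\,(1+c|\Xi(t_i)|^2)^{1/2}.
\]
For $h=b$, the mean of $|\Xi(t_i)|^2$ is at least $c|\Xi|^2$, so $|\Xi(t_i)|\geq c|\Xi|$ for a positive fraction of the indices. Thus
\begin{equation}\label{decay}
|e^{N\Theta_b(G,L+i\Xi)}|\leq e^{N\Theta_b(G,L)}(1+c|\Xi|^2)^{-cN}.
\end{equation}
For $h=a/\sqrt\lambda$, any three eigenvalues contain one with $|\Xi(t_i)|\geq cN^{-8}|\Xi|$, by Lagrange interpolation. In both cases the integral~\eqref{Fourier} converges absolutely, and for $\mathcal P=1$ it is at most $CN^Ce^{N\Theta_h(G,L)}$.

We now choose $L$. Let $\Lambda=\diag(1_k,0)$. The concave function $G\mapsto\tr\Lambda\log G$ has the gradient
\[
\mathsf L=\int_0^\infty(G+u)^{-1}\Lambda(G+u)^{-1}du,\qquad\tr\mathsf LG=k.
\]
Put $L^\circ(t)=\mathsf L_{11}+t(\mathsf L_{12}+\mathsf L_{21})+t^2\mathsf L_{22}$. The resolvent expansion gives
\begin{equation}\label{Lcoeff}
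L_0^\circ=1+O(\delta),\qquad L_1^\circ=-y+O(\delta|y|),\qquad L_2^\circ=y^2/3+O(\delta|y|^2).
\end{equation}
Let $\pi$ be the two-point law with moments $0,1,h_3$. Its atoms are bounded and its fourth moment is $1+h_3^2$. The map
\[
\mathcal E(P)=\int\begin{pmatrix}1&t\\t&t^2\end{pmatrix}\otimes P(t)\,d\pi(t)
\]
is positive and unital. The operator Jensen inequality~\cite{Choi} therefore gives $\mathcal E(\log P)\leq\log\mathcal E(P)$ for $P>0$. We take $P=(L^\circ)^{-1}$, for which $\tr\mathsf L\mathcal E(P)=k$, and use concavity:
\begin{equation}\label{Jensen}
-\int\log\det L^\circ\,d\pi\leq\tr\Lambda\log\mathcal E(P)\leq\tr\Lambda\log G+\tr\mathsf L(\mathcal E(P)-G)=\tr\Lambda\log G.
\end{equation}
By~\eqref{Lcoeff}, the coefficient of $t^j$ in $\log\det L^\circ(t)$ is $O((C|y|)^j)$, and that of $t^4$ is $\tr y^4/36+O(\delta|y|^4)$. Replacing $\pi$ by the law of $h$ thus yields
\[
\Theta_h(G,L^\circ)\leq\tr\Lambda\log G-\Bigl(\frac{h_4-h_3^2-1}{36}-C\delta\Bigr)\tr y^4.
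\]

To gain one more term, put $p_2(t)=t^2-h_3t-1$ and
\[
\ell=G_{22}-h_3G_{12}-G_{11},\qquad L(t)=L^\circ(t)-c_0\,p_2(t)\,\ell,
\]
with a small constant $c_0>0$. Since $\av{p_2(h)}=\av{hp_2(h)}=0$, we have $\av{p_2(h)L^\circ(h)^{-1}}=O(|y|^2)$. So the passage from $L^\circ$ to $L$ changes $\Theta_h$ by $-c_0|\ell|^2+O(c_0|\ell||y|^2+c_0^2|\ell|^2)$. We arrive at
\begin{equation}\label{entropy}
\Theta_h(G,L)\leq\tr(\log G)_{11}-\frac{c_0}2|\ell|^2-\Bigl(\frac{h_4-h_3^2-1}{36}-C\delta-Cc_0\Bigr)\tr y^4.
\end{equation}
Note that $L$ depends on $h$ only through $h_3$.

\paragraph*{Step 4: localisation.}
We return to $G$ and $G'$ from Step~1. For $h=b$ we apply~\eqref{entropy} to $G'$ with its diagonal blocks exchanged. For $h=a/\sqrt\lambda$ we apply it to $G^\lambda=\diag(1,\lambda^{-1/2})\,G\,\diag(1,\lambda^{-1/2})$. We denote the resulting quantities by $\Theta_b,\ell_b$ and $\Theta_a,\ell_a$. Explicitly,
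\[
\ell_b=(y-Z)^2+s-\beta_3(y-Z)-1,\qquad\ell_a=1/\lambda-\alpha_3y/\lambda^2-y^2-s,
\]
so that
\begin{equation}\label{ellsum}
\ell_a+\ell_b=(1/\lambda-1)-(\alpha_3/\lambda^2+\beta_3)\,y+O(|Z|).
\end{equation}

The leading terms in~\eqref{entropy} nearly cancel $\log\det s=\tr(\log G)_{11}+\tr(\log G)_{22}$. First, $\tr(\log G)_{22}$ is smooth and even in $y$ at fixed $s$. So it differs from $\tr(\log G')_{22}$ by $O(|Z||y|+|Z|^2)$. Second, we have the convergent expansion
\[
\tr(\log G)_{11}=\log\det G_{11}-\tfrac12\tr G_{12}^2+\tfrac13\tr G_{12}^2(2G_{11}+G_{22}-3)+\ldots,
\]
whose omitted terms have degree at least four in $G-1$ and at least two in $G_{12}$. Differentiation with respect to $\lambda$ gives
\[
\tr(\log G^\lambda)_{11}-\tr(\log G)_{11}=-(1-\lambda)\bigl(\tfrac16+O(\delta)\bigr)|y|^2.
\]
We fix $c_0$ and $\delta$ so small that the quartic gain for $b$ dominates all quartic errors. Then
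\begin{equation}\label{boson}
\begin{split}
\mathcal S:=\Theta_a+\Theta_b-\log\det s\leq{}&-c\,(|\ell_a|^2+|\ell_b|^2+|y|^4)\\
&-(1-\lambda)\bigl(\tfrac16+O(\delta)\bigr)|y|^2+C|Z|(|y|+|Z|).
\end{split}
\end{equation}
In the regime (E), Eq.~\eqref{ellsum} gives $|\ell_a|^2+|\ell_b|^2\geq c|y|^2-C|Z|^2$, which absorbs the term $|Z||y|$. In the regime (C), the quartic term absorbs the second line of~\eqref{boson}. In both regimes we find
\begin{equation}\label{localise}
N\mathcal S\leq C-cN(|\ell_b|^2+|y|^4).
\end{equation}

In the regime (G) take $k=1$. Either $|y|\geq c(1-\lambda)$, or $|\ell_a+\ell_b|\geq c(1-\lambda)$ by~\eqref{ellsum}. Hence $N\mathcal S\leq C-cN(1-\lambda)^3\leq C-cN^{1/4}$. Together with~\eqref{count} and~\eqref{fermion}, this proves the claim for (G).

\paragraph*{Step 5: expansion in the moments.}
Let $\varepsilon=N^{-2/9}$, so that $N\varepsilon^4=N^{1/9}$ and $N\varepsilon^5=N^{-1/9}$. By~\eqref{fermion} and~\eqref{localise} we may restrict~\eqref{count} to
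\[
\|Q\|\leq\varepsilon,\q\ |y|\leq\varepsilon,\qquad|\ell_b|\leq\varepsilon^2.
\]
This region depends on $b$ only through $\beta_3$. On it $\mathcal M_0$ is close to the identity, and by~\eqref{lowrank}
\[
\det\mathcal M=\det\mathcal M_0\,\det(1+\mathcal K\mathcal Y^*\mathcal M_0^{-1}\mathcal Y).
\]
We expand $\mathcal M_0^{-1}$ in powers of $b$; the coefficient of $b^j$ is $O((C\varepsilon)^j)$. Up to $O(N^{-D})$, the second determinant is then a polynomial $\mathcal P$ in the entries of finitely many matrices $W^*b^jW$. Its degree and its coefficients are bounded, and they do not depend on $b$.

We integrate over $W$ by~\eqref{Fourier}. By~\eqref{decay} we may restrict to $|\Xi|\leq\varepsilon^2$. The coefficients of $t$ and $t^2$ in $(L+i\Xi)(t)$ are then $O(\varepsilon)$ and $O(\varepsilon^2)$. Wick's rule expresses $\E_{L+i\Xi}\mathcal P$ as a polynomial in $1/N$ and in normalised traces. Each trace is taken of a power of $b$ times a product of entries of $(L+i\Xi)(b)^{-1}$. After a Taylor expansion this is, up to $O(N^{-D})$, a polynomial of bounded degree in finitely many $\beta_j$.

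The remaining dependence on $b$ sits in the factor
\[
\prod_{i=1}^N\frac{\det(\mathsf c_2+\mathsf s_2\hat Z+t_i\mathsf s_2)}{\det(L+i\Xi)(t_i)}=\exp\Bigl(N\sum_{j\geq0}\beta_j\varphi_j\Bigr).
\]
The coefficients $\varphi_j=O((C\varepsilon)^j)$ depend on $b$ only through $\beta_3$. We keep the terms with $j\leq4$ in the exponent. The sum of the others is $O(N^{-1/9})$. Its exponential is thus, up to $O(N^{-D})$, a polynomial of bounded degree in finitely many $\beta_j$.

By~\eqref{fermion}, \eqref{decay} and~\eqref{localise}, each of these errors is integrated against a weight of total absolute mass $O(N^C)$. We take $D=C+1$. The degree and the number of variables then depend only on $k$. Integration over $Z,y,s,V,Q,\Xi$ gives the polynomial $\mathsf P$.

\subsection{Proof of Proposition~\ref{prop:gauss}}\label{app:gauss}

\paragraph*{Step 1: conditioning on $U$.}
Put $Y^\circ=Ub^\circ U^*$ and $h=(a^{-1}-Y^\circ)^{-1}=(1-aY^\circ)^{-1}a$. By the first part of Proposition~\ref{prop:null}, $(1-aY^\circ)^{-1}$ is bounded in the free model and w.o.p. For small complex $w$ let $N_w=1-a(Y^\circ+w)$. Then
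\[
\av{\log N_w^*N_w}=\av{\log N_0^*N_0}-2\,\RE\sum_{j\geq1}w^j\av{h^j}/j.
\]
We replace the logarithm by a smooth, compactly supported function and take Fourier coefficients on a small circle. Theorem~\ref{thm:free} and concentration show that w.o.p.\ $\av{h^j}$ is within $N^{-9/10}$ of its free value for $j\leq4$.

In the free model, $m(w)=\av{h(1-wh)^{-1}}$ satisfies $m(0)=0$ and the subordination relation
\[
m=\av{a(1-ua)^{-1}},\qquad u=w+\mathsf R(m),
\]
where $\mathsf R$ is the $R$-transform of $b^\circ$. Both facts follow from the moment--cumulant formula when $a$ is replaced by $sa$ with small $s$. They extend analytically to $s\in[0,1]$ by Proposition~\ref{prop:null}. Inverting the series gives, up to $O(1/N)$ in the coefficients,
\[
w=\Bigl(t+\frac1\lambda-1\Bigr)m-\Bigl(\frac{\alpha_3}{\lambda^3}+\beta_3\Bigr)m^2-\Bigl(\frac{\alpha_4}{\lambda^4}-\frac{2\alpha_3^2}{\lambda^5}+\beta_4-2\Bigr)m^3+\ldots
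\]
So w.o.p.\ the moments $\hat\alpha_j$ of $\hat a=\sqrt t\,h$ satisfy, up to $O(N^{-9/10})$,
\begin{equation}\label{hatmoments}
\begin{gathered}
\hat\alpha_1=0,\qquad\hat\alpha_2=1+\frac{\lambda-1}t,\qquad\hat\alpha_3=\frac{\gamma}{t^{3/2}}+O(|\lambda-1|),\\
\hat\alpha_4=\frac\kappa{t^2}+O(|\gamma|+|\lambda-1|).
\end{gathered}
\end{equation}
The numbers $q_j/\sqrt t$ are the eigenvalues of $\hat a^{-1}-\Gamma$. Given $U$, they are determinantal~\cite{BrH,Johansson}. Up to a gauge factor the kernel is
\begin{equation}\label{BHkernel}
K(q,q')=N\iint\frac{du\,dv}{(2\pi i)^2}\frac{e^{N[S(u)+qu-S(v)-q'v]}}{v-u},\qquad S(u)=-\frac{u^2}2-\av{\log(1-u\hat a)}.
\end{equation}
Here $v$ runs up the imaginary axis, and $u$ encircles the eigenvalues of $\hat a^{-1}$ on both sides of it counter-clockwise. Near the origin,
\begin{equation}\label{Sexp}
S(u)=\hat\alpha_1u+(\hat\alpha_2-1)\frac{u^2}2+\hat\alpha_3\frac{u^3}3+\hat\alpha_4\frac{u^4}4+O(u^5).
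\end{equation}

\paragraph*{Step 2: global contours.}
On the imaginary axis, Jensen's inequality gives
\begin{equation}\label{vertical}
\RE S(iy)\geq\tfrac12\bigl[y^2-\log(1+\hat\alpha_2y^2)\bigr].
\end{equation}
For real $s$, let $y(s)\in[0,1]$ be the smallest $y\geq0$ with $\av{((\hat a^{-1}-s)^2+y^2)^{-1}}\leq1$. The function $y\mapsto\RE S(s+iy)$ decreases on $[0,y(s)]$ and increases afterwards. Biane~\cite{Biane} showed that $S'(s+iy(s))$ is real and decreasing in $s$. Hence $\Sigma(s)=\RE S(s+iy(s))$ is concave, and $\Sigma(0)\geq-o(1)$ by~\eqref{vertical}.

Suppose that $\RE S\leq-c$ at a small fixed point $u_0$ with $\RE u_0\neq0$. We can then continue the $u$-contour vertically from $u_0$ to the curve $s+iy(s)$, and along this curve away from the imaginary axis. In the lower half-plane we use the mirror image. By concavity, $\RE S(u)\leq-c'(1+|u|)$ on this continuation. It encloses all poles on its side. Its length is $O(N)$ per unit interval of $s$, because $y(s)$ takes each positive value at most $2N$ times. So it gives an exponentially small contribution when $q,q'=o(1)$. By~\eqref{vertical}, the same is true of the imaginary $v$-axis outside a fixed neighbourhood of the origin.

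\paragraph*{Step 3: local contours.}
Fix a small $\delta>0$. At a cusp we let $u$ follow the four diagonal rays up to radius $\delta$ and keep $v$ on the imaginary axis. The singularity at $u=v=0$ is integrable. We rescale $u$ and $v$ by $(N\hat\alpha_4)^{-1/4}$. By~\eqref{hatmoments}, \eqref{Sexp} and dominated convergence, the kernel of the $\xi_j$ converges to $K_\tau$, uniformly on compact sets. All powers of $t$ cancel.

At an edge we may assume $\gamma>0$ by reflection. The right $u$-contour follows the rays $\arg u=\pm\pi/3$ up to radius $\delta$. The left one passes through $u_0=-2\delta$ and is negligible by Step~2. The $v$-contour follows the rays $\arg v=\pm2\pi/3$ up to radius $\delta$, and then the circle $|v|=\delta$ to the imaginary axis. On these arcs $\RE S(v)\geq c\delta^4$, because $\RE v^3\geq0$ with equality only on the axis, where $\RE v^4>0$. Rescaling by $(N\hat\alpha_3)^{-1/3}$ gives $K_{\rm Ai}$. Finally, we move the vertices of the two local contours to $\pm N^{-1/3}$. For $q=q'\leq0$, the factor $e^{Nq(u-v)}$ then bounds the density of the $\xi_j$ by $Ce^{-c\xi}+Ce^{-cN}$ throughout $|q|=O(N^{-1/2})$. This proves~\eqref{tail}.

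All estimates are uniform on an event of overwhelming probability, so we can average over $U$. This completes the proof.

\begin{thebibliography}{99}
\bibitem{FIL} P.~J. Forrester, J.~R. Ipsen and D.-Z. Liu, \emph{Matrix product ensembles of Hermite type and the hyperbolic Harish-Chandra--Itzykson--Zuber integral}, Ann. Henri Poincar\'e \textbf{19} (2018).
\bibitem{Kieburg} M. Kieburg, \emph{Products of complex rectangular and Hermitian random matrices}, arXiv preprint (2019).
\bibitem{CL} Z. Che and B. Landon, \emph{Local spectral statistics of the addition of random matrices}, Probab. Theory Relat. Fields \textbf{175} (2019).
\bibitem{JP} H.~C. Ji and J. Park, \emph{Tracy--Widom limit for free sum of random matrices}, Ann. Probab. \textbf{53} (2025).
\bibitem{BES} Z. Bao, L. Erd\H{o}s and K. Schnelli, \emph{Spectral rigidity for addition of random matrices at the regular edge}, J. Funct. Anal. \textbf{279} (2020).
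\bibitem{Ahn} A. Ahn, \emph{Airy point process via supersymmetric lifts}, Probab. Math. Phys. \textbf{3} (2022).
\bibitem{DJ} X. Ding and H.~C. Ji, \emph{Local laws for multiplication of random matrices}, Ann. Appl. Probab. \textbf{33} (2023).
\bibitem{GHW} A. Guionnet, J. Huang and X. Wang, \emph{Bulk universality for polynomials of Wigner matrices}, arXiv:2612.10014.
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{BrH} E. Br\'ezin and S. Hikami, \emph{Universal singularity at the closure of a gap in a random matrix theory}, Phys. Rev. E \textbf{57} (1998).
\bibitem{TW} C.~A. Tracy and H. Widom, \emph{The Pearcey process}, Commun. Math. Phys. \textbf{263} (2006).
\bibitem{CP} M. Capitaine and S. P\'ech\'e, \emph{Fluctuations at the edges of the spectrum of the full rank deformed GUE}, Probab. Theory Relat. Fields \textbf{165} (2016).
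\bibitem{HHN} W. Hachem, A. Hardy and J. Najim, \emph{Large complex correlated Wishart matrices: the Pearcey kernel and expansion at the hard edge}, Electron. J. Probab. \textbf{21} (2016).
\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder, \emph{Cusp universality for random matrices I}, Commun. Math. Phys. \textbf{378} (2020).
\bibitem{EHR} L. Erd\H{o}s, J. Henheik and V. Riabov, \emph{Cusp universality for correlated random matrices}, Commun. Math. Phys. \textbf{406} (2025).
\bibitem{Moreillon} P. Moreillon, \emph{Density of the free additive convolution of multi-cut measures}, Int. Math. Res. Not. (2024).
\bibitem{Haagerup} U. Haagerup, \emph{On Voiculescu's R- and S-transforms for free non-commuting random variables}, Fields Inst. Commun. \textbf{12} (1997).
\bibitem{MO} A. Maltsev and M. Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, Probab. Theory Relat. Fields (2024).
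\bibitem{Johansson} K. Johansson, \emph{Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices}, Commun. Math. Phys. \textbf{215} (2001).
\bibitem{TV} T. Tao and V. Vu, \emph{Random matrices: universality of local eigenvalue statistics}, Acta Math. \textbf{206} (2011).
\bibitem{Parraud} F. Parraud, \emph{On the operator norm of non-commutative polynomials in deterministic matrices and iid Haar unitary matrices}, Probab. Theory Relat. Fields \textbf{182} (2022).
\bibitem{Meckes} E.~S. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press (2019).
\bibitem{Zirnbauer} M.~R. Zirnbauer, \emph{Supersymmetry for systems with unitary disorder: circular ensembles}, J. Phys. A \textbf{29} (1996).
\bibitem{BB} S.~T. Belinschi and H. Bercovici, \emph{A new approach to subordination results in free probability}, J. Anal. Math. \textbf{101} (2007).
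\bibitem{AHK} O. Arizmendi, T. Hasebe and Y. Kitagawa, \emph{Free multiplicative convolution with an arbitrary measure on the real line}, arXiv preprint (2025).
\bibitem{Biane} P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. \textbf{46} (1997).
\bibitem{CM} B. Collins and C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).
\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e, \emph{Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. \textbf{33} (2005).
\bibitem{LS} J.~O. Lee and K. Schnelli, \emph{Extremal eigenvalues and eigenvectors of deformed Wigner matrices}, Probab. Theory Relat. Fields \textbf{164} (2016).
\bibitem{Shapiro} J.~H. Shapiro, \emph{Composition Operators and Classical Function Theory}, Springer (1993).
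\bibitem{Choi} M.-D. Choi, \emph{A Schwarz inequality for positive linear maps on $C^*$-algebras}, Illinois J. Math. \textbf{18} (1974).
\end{thebibliography}

\end{document}
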